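\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Hd{\mathcal{H}^d}
\def\I{\mathcal{I}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{On the minimal mass for bistable invasion,\\ and the emergence of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the initial data of least mass that escape extinction in a nearly balanced bistable equation, such as $u_t-\Delta u=u(1-u)(u-\frac12+\e)$. For this equation on the line, we prove that the minimal mass is of order $|\ln\e|^{\ln2/\ln3}$, whereas an interval needs a mass of order $|\ln\e|$. Surviving data with a mass of the optimal order always charge a Cantor set in the limit. Along any sequence $\e_n\to0$ realizing the lower limit of the normalized minimal mass, the rescaled minimizers converge to a multiple of the middle-third Cantor measure.

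Two applications follow. First, we prove the conjecture of Garnier, Roques and Hamel that two intervals may invade while one interval of the same total length goes extinct. Second, in dimension $N\ge2$, we find the order of the minimal mass with and without radial symmetry. The two orders differ, so that optimal data are not radial.
\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Statement of the problem}

We are interested in the least amount of population needed to start an invasion, and in the way it should be distributed. Consider
\begin{equation}\label{eq:main}
u_t-\Delta u=f_\e(u):=f(u)+\e g(u)\quad\hbox{in }(0,\infty)\times\R^N,\qquad u(0,\cdot)=u_0,\quad 0\le u_0\le1,
\end{equation}
where $\e>0$ is small and $f,g\in\mathcal C^2([0,1])$ satisfy, for some $\theta\in(0,1)$ and $\lambda_0,\lambda_1,c>0$,
\begin{equation}\tag{H}
\begin{array}{l}
f(0)=f(\theta)=f(1)=0,\quad f<0\hbox{ in }(0,\theta),\quad f>0\hbox{ in }(\theta,1),\quad \int_0^1f=0,\\[3pt]
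f'(0)=-\lambda_0^2,\quad f'(\theta)>0,\quad f'(1)=-\lambda_1^2,\qquad g(0)=g(1)=0,\quad g(s)\ge cs(1-s).
\end{array}
\end{equation}
The model is the cubic $f_\e(u)=u(1-u)(u-\frac12+\e)$. We say that $u$ \emph{goes extinct} if $u(t,\cdot)\to0$ uniformly, and \emph{invades} if $u(t,\cdot)\to1$ locally uniformly. Let $\mathcal B_\e$ be the set of integrable initial data whose solution does not go extinct, and
\begin{equation}\label{eq:pb}
m_N(\e):=\inf_{u_0\in\mathcal B_\e}\int_{\R^N}u_0 .
\end{equation}

Along an increasing family of data, the transition from extinction to invasion is sharp \cite{Zlatos,DuMatano,Polacik}, and the threshold has been estimated for some families \cite{ADF}. These results do not compare different shapes. Problem \eqref{eq:pb} was introduced by Nadin \cite{Nadin}, who obtained for $N=1$ the existence of a minimizer and a first order optimality condition. A finite horizon version is studied in \cite{NT,MNT}. Fragmentation has a non-monotone effect \cite{AHR}, and Alfaro, Du, Hamel and Roques \cite{ADHR} recently found nonlinearities for which a finely fragmented set does better than an interval. To our knowledge, neither the order of $m_N(\e)$ nor the shape of the minimizers has been determined in the literature.

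Let us describe the mechanism informally for $N=1$. By the theory of slow motion \cite{CarrPego,FuscoHale,Chen}, an interval of length $\ell$ where $u\simeq1$ lives for a time $e^{\lambda_1\ell}$, and a gap of length $b$ closes in a time $e^{\lambda_0b}$. The term $\e g$ is only felt at time $1/\e$. We thus set
$$\Lambda:=\frac1{\lambda_1}\ln\frac1\e,\qquad \kappa:=\frac{\lambda_1}{\lambda_0},\qquad d:=\frac{\ln2}{\ln(2+\kappa)}\in(0,1).$$
One interval needs a length close to $\Lambda$ to invade. But two intervals of length $\ell$, at a distance slightly less than $\kappa\ell$, merge into one of length almost $(2+\kappa)\ell$. Iterating, one reaches the length $\Lambda$ with a mass of order $\Lambda^d$. We will show that no datum does better, and that this hierarchical structure is forced.

\subsection{Statement of the main results}

Hypothesis (H) is assumed throughout. We write $A\asymp B$ if $A/B$ stays between two positive constants.

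\begin{thm}\label{thm:mass}
One has $m_1(\e)\asymp\Lambda^d$ as $\e\to0$. The upper bound is achieved by the indicator function of a finite union of intervals, whose solution invades.
\end{thm}

We may therefore define
$$\rho:=\liminf_{\e\to0}\Lambda^{-d}\,m_1(\e)\in(0,\infty).$$
Let $\mathcal K$ be the Cantor set obtained from $[0,1]$ by keeping, at each step, the two extreme subintervals of relative length $1/(2+\kappa)$. Let $\Hd$ be the Hausdorff measure defined with the sums $\sum(\diam)^d$, so that $\Hd|_{\mathcal K}$ is the natural probability measure on $\mathcal K$. For the cubic, $\kappa=1$ and $\mathcal K$ is the middle-third Cantor set.

\begin{thm}\label{thm:cantor}
Let $N=1$, $\e_n\to0$, and $u_0^n\in\mathcal B_{\e_n}$. Given $x_n\in\R$, define the measures
$$\mu_n:=\Lambda_n^{1-d}\,u_0^n(x_n+\Lambda_ny)\,dy .$$
\begin{enumerate}
\item If $\int u_0^n=O(\Lambda_n^d)$, then for suitable $x_n$ a subsequence of $(\mu_n)$ converges vaguely to a measure
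$$\mu\ge\rho\,\Hd|_X,$$
where $X$ is a Cantor set with $1\le\Hd(X)<\infty$.
\item If $\Lambda_n^{-d}\int u_0^n\to\rho$, then for suitable $x_n$ the sequence $(\mu_n)$ converges narrowly to $\rho\,\Hd|_{\mathcal K}$.
\end{enumerate}
\end{thm}

The first part applies to the minimizers along every sequence $\e_n\to0$. The second one applies to the minimizers along every sequence realizing $\rho$. We do not know whether $\Lambda^{-d}m_1(\e)$ converges; it may well oscillate periodically in $\ln\Lambda$.

\subsection{Application 1}

For $N=1$ and $r\ge0$, let $L_\e^*(r)$ be the critical value of $L$ separating extinction from invasion for the datum $\mathbf 1_{(-L-r,-r)\cup(r,L+r)}$. The simulations of Garnier, Roques and Hamel \cite{GRH} led to the conjecture that one may have $L_\e^*(r)<L_\e^*(0)$. A formula for the derivative of $L^*_\e$ is given in \cite{Nadin}, and the conjecture is left open in \cite{ADHR}.

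\begin{prop}\label{prop:two}
For all $y\ge0$,
$$\lim_{\e\to0}\frac{L_\e^*(\Lambda y)}{\Lambda}=\min\Big\{1,\ \max\Big\{\frac12-y,\ \frac{2y}\kappa\Big\}\Big\}.$$
In particular, for $y=\kappa/(4+2\kappa)$ one has $L_\e^*(\Lambda y)/L_\e^*(0)\to2/(2+\kappa)<1$, and the conjecture holds for all small $\e$.
\end{prop}

For the cubic, splitting the interval in two saves one third of the mass.

\subsection{Application 2}

Let $m_N^{\rm rad}(\e)$ be the infimum in \eqref{eq:pb} over radially symmetric data.

\begin{prop}\label{prop:dim}
For all $N\ge2$, as $\e\to0$,
$$m_N^{\rm rad}(\e)\asymp\e^{1-N}\Lambda^d\qquad\hbox{and}\qquad m_N(\e)\asymp\e^{1-N}.$$
Both upper bounds are achieved by indicator functions whose solutions invade.
\end{prop}

Hence, for small $\e$, no radial datum is optimal, even up to a fixed factor. For comparison, the critical ball has a volume of order $\e^{-N}$.

\section{Proof of Theorems \ref{thm:mass} and \ref{thm:cantor}}

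\subsection{Preliminaries: persistence and merging}

The letters $c,C$ denote positive constants independent of $\e$. We extend $f,g$ to compactly supported $\mathcal C^2$ functions on $\R$ and set $F(s):=-\int_0^sf$. We fix $\delta\in(0,1/10)$ and $\nu>0$ such that $f_\e'\le-\nu$ within distance $3\delta$ of $0$ and of $1$, for all small $\e\ge0$. A solution lying below $\delta$ at some time goes extinct. If the data of two solutions agree on $\{|x_i|\le D\hbox{ for all }i\le n\}$, the maximum principle gives
\begin{equation}\label{eq:speed}
|u-\tilde u|(t,x)\le2\sum_{i\le n}e^{C_0t+|x_i|-D}.
\end{equation}

An \emph{$\eta$-supersolution} is a continuous function $u:[0,T]\times\R^N\to[0,1]$ satisfying $u_t-\Delta u\ge f(u)-\eta$ classically for $t>0$. An \emph{$\eta$-subsolution} satisfies $u_t-\Delta u\le f(u)+\eta$ instead. Solutions of \eqref{eq:main} are $0$-supersolutions and $C\e$-subsolutions. Indicator functions are handled by comparison with continuous data, which shifts the endpoints by at most $1$. The change $u\mapsto1-u$ exchanges the two notions, and exchanges $\lambda_0$ and $\lambda_1$. Each statement on supersolutions thus has a \emph{dual} statement on subsolutions, and we choose constants valid for both.

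A continuous function $\xi\ge0$ on $[0,T]\times\R^N$ is \emph{$\eta$-admissible} if, at each point where $t>0$ and $\xi>0$, it is touched from above by a smooth function $\hat\xi$ with $|\nabla\hat\xi|=1$ and $\hat\xi_t-\Delta\hat\xi\ge-\eta$ at that point. For $N=1$, the distance to a fixed interval is $0$-admissible. The next lemma combines the correction of Fife and McLeod \cite{FM} with the use of distance functions in \cite{ESS}. We need the sharp constant $1/(2\lambda_1)$.

\begin{lem}\label{lem:barrier}
There exist $c_1,C_1,K_1>0$ such that the following holds for all small $\eta>0$ and $\e\ge0$. Let $u$ be an $\eta$-supersolution with $u_t-\Delta u\ge f_\e(u)-\eta$, and let $\xi$ be $\eta$-admissible. Assume that $u(0,\cdot)\ge1-\delta$ on $\{\xi(0,\cdot)\le w_0\}$, and that
$$w(t):=w_0-K_1+(c_1\e-C_1\eta)t\ge\frac1{2\lambda_1}\ln\frac1\eta\quad\hbox{on }[0,T].$$
Then on $\{\xi(t,x)\le w(t)\}$ one has $u\ge1-2\delta$, and $u\ge1-\delta/2$ if moreover $t\ge K_1$.
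\end{lem}

\begin{proof}
{\bf Step 1: the profile.} For small $\sigma\ge0$, let $P(s):=F(s)-\eta s^2-\sigma\int_s^1\sqrt{2F}$. Let $\psi$ solve $\psi''=P'(\psi)$ with $\psi(0)=1/2$ and $\psi'(0)=\sqrt{2P(1/2)}$, on its maximal interval of increase $(z_-,z_+)$. There, $\psi'=\sqrt{2P(\psi)}$ and $0<\psi<1$. We extend $\psi$ by the constant $\psi(z_+)$ beyond $z_+$. This constant is close to $1$ and nonincreasing in $\sigma$. We have
\begin{equation}\label{eq:psi}
0\le\psi'\le\sqrt{2F(\psi)},\qquad\psi''+f(\psi)\ge\sigma\psi'-2\eta .
\end{equation}
Also $\psi'\ge c$ where $\delta/4\le\psi\le1-\delta/4$. Hence, for some fixed $K_0$, one has $\psi(z)\le\delta/4$ if $z\le-K_0$, and $\psi(z)\ge1-\delta/4$ if $z\ge K_0$.

If $\sigma>0$, then $0<P\le F$ on $[C\sqrt\sigma,1/2]$. As $\sqrt{2F(s)}=\lambda_0s+O(s^2)$, this gives
\begin{equation}\label{eq:zminus}
-z_-\ge\frac1{2\lambda_0}\ln\frac1\sigma-C.
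\end{equation}
If $\sigma=0$, then $z_-=-\infty$. The substitution $y=\sqrt{F(s)}/s$ near $s=1$ in $\int ds/\sqrt{2P}$ gives, for a fixed small $y_0$,
\begin{equation}\label{eq:zplus}
z_+=\frac1{\lambda_1}\int_{\sqrt\eta}^{y_0}\frac{1+O(y)}{\sqrt{y^2-\eta}}\,dy+O(1)=\frac1{2\lambda_1}\ln\frac1\eta+O(1).
\end{equation}

{\bf Step 2: the subsolution.} Take $c_1$ such that $g\ge c_1\sqrt{2F}$ on $[0,1]$. Distinguishing whether $\psi\in[\delta,1-\delta]$ or not, we find $M$ such that
$$f_\e(\psi)-f_\e(\psi-q)\le-\nu q+Mq\psi'\quad\hbox{for }0\le q\le2\delta .$$
Let $q(t):=\delta e^{-\nu t}+3\eta/\nu$, $C_1:=1+3M/\nu$, and
$$s(t):=s_0+(\sigma+c_1\e-\eta)t-M\int_0^tq\ \ge\ s_0-M\delta/\nu+(\sigma+c_1\e-C_1\eta)t .$$
At a point where $|\nabla\hat\xi|=1$ and $\hat\xi_t-\Delta\hat\xi\ge-\eta$, the function $U=\psi(s(t)-\hat\xi)-q(t)$ satisfies, by \eqref{eq:psi},
\begin{equation}\label{eq:sub}
U_t-\Delta U\le(s'+\eta)\psi'-\psi''-q'\le f_\e(\psi)-Mq\psi'+\nu q-\eta\le f_\e(U)-\eta .
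\end{equation}
At the junction $z_+$ we use here the smooth continuation of $\psi$, which lies below $\psi$.

Now take $\sigma=0$, $s_0=w_0-K_0$, and $\underline u:=\psi(s(t)-\xi)-q(t)$. If $K_1$ is large, \eqref{eq:zplus} gives $s(t)>z_+$. Thus $\underline u=\psi(z_+)-q(t)$ near the points where $\xi=0$, and \eqref{eq:sub} holds there too. So $\underline u$ is a bounded viscosity subsolution, and $\underline u(0,\cdot)\le u(0,\cdot)$. By comparison $\underline u\le u$. For large $K_1$ we have $s(t)\ge w(t)+K_0$, and $q(t)\le\delta/4$ for $t\ge K_1$. The conclusion follows.
\end{proof}

With $\eta=\eta_\e:=c_1\e/(2C_1)$, the function $w$ grows linearly. A solution which is larger than $1-\delta$ on expanding balls invades, because $1$ is the only entire solution with values in $[1-\delta,1]$. Taking $\xi=|x-x_0|$, we obtain for $N=1$:
\begin{equation}\label{eq:inv}
\hbox{if $u(t,\cdot)\ge1-\delta$ on an interval of length $\Lambda+C$ for some $t$, then $u$ invades.}
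\end{equation}

\begin{lem}\label{lem:merge}
Let $N=1$. There exists $K>0$ such that the following holds for all large $T$ and all $T^{-1}$-supersolutions $u$. Write $J^-$ for the interval $J$ shortened by $K$ at each finite end.
\begin{itemize}
\item[(i)] Assume $u(0,\cdot)\ge1-\delta$ on an interval $J$, possibly unbounded, with $|J|\ge\lambda_1^{-1}\ln T+K$. Then $u\ge1-2\delta$ on $[0,T]\times J^-$ and $u\ge1-\delta/2$ on $[K,T]\times J^-$.
\item[(ii)] If two such intervals are at distance at most $\lambda_0^{-1}\ln T-K\ln\ln T$, and $H$ is their convex hull, then $u(T,\cdot)\ge1-\delta/2$ on $H^-$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Apply Lemma \ref{lem:barrier} with $\e=0$, $\eta=1/T$, $w_0=\frac1{2\lambda_1}\ln T+K_1+C_1$, and $\xi$ the distance to $J$ shortened by $w_0$ at each end.

(ii) Let $(-b,b)$ be the gap. At $x=\pm(b+w_0)$, the subsolutions used in (i) give $u\ge\psi(z_+)-q(t)$, where $\psi$ is the profile with $\sigma=0$. Now take $\sigma=(\ln T)^2/T$, $s_0=-b-K_0$, and
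$$\underline u(t,x):=\psi(s(t)+|x|)-q(t),\qquad|x|\le b+w_0 .$$
If $K$ is large, \eqref{eq:zminus} gives $s(t)\ge s_0-M\delta/\nu>z_-$, so $\underline u$ is well defined. It is a viscosity subsolution by \eqref{eq:sub} with $\hat\xi=\pm x$. It lies below $u$ at $t=0$, and also at both ends since $\max\psi$ is nonincreasing in $\sigma$. Finally $s(T)\ge(\ln T)^2-C\ln T\ge K_0$. Hence $u(T,x)\ge1-\delta/2$ for $|x|\le b+w_0$, and (i) covers the rest of $H^-$.
\end{proof}

\subsection{The upper bound}

Fix $L_0$ large, and let
$$L_{k+1}:=(2+\kappa)L_k-2K\ln L_k-2K,\qquad T_k:=e^{\lambda_1(L_k-K)},\qquad t_k:=\sum_{j<k}T_j\le T_k .$$
Since $L_{k+1}\ge2L_k$, the series $\sum L_k^{-1}\ln L_k$ converges. Thus $L_k\asymp(2+\kappa)^k$, that is, $2^k\asymp L_k^d$.

\begin{lem}\label{lem:seed}
For all $k$ there exist a union $E_k\subset[-kK,L_k+kK]$ of $2^k$ intervals of length $L_0$, and a point $p_k\in[K,L_k-K]$, with the following property. If $u$ is a $T_k^{-1}$-supersolution and $u(0,\cdot)\ge1-\delta$ on $E_k$, then
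$$u(t_k,\cdot)\ge1-\delta\hbox{ on }[0,L_k],\qquad u(t,p_k)\ge1-2\delta\hbox{ for }0\le t\le t_k+T_k .$$
For $k\ge1$, the first bound holds with $\delta/2$.
\end{lem}

\begin{proof}
Take $E_0=[0,L_0]$ and $p_0=L_0/2$. With $b_k:=\kappa L_k-2K\ln L_k$, set
$$E_{k+1}:=(E_k-K)\cup(E_k+L_k+b_k-K).$$
By induction, at time $t_k$ we have $u\ge1-\delta$ on two intervals of length $L_k$ at distance $b_k$. Lemma \ref{lem:merge}(ii) with $T=T_k$ gives the first bound at time $t_{k+1}$. Let $p_{k+1}$ be the left copy of $p_k$ if $p_k\ge L_k/2$, and the right copy otherwise. Then $p_{k+1}\in[K,L_{k+1}-K]$. The second bound holds until $t_{k+1}$ by induction, and afterwards by Lemma \ref{lem:merge}(i).
\end{proof}

Take the least $k$ with $L_k\ge2\Lambda$. By Lemma \ref{lem:seed} and \eqref{eq:inv}, the indicator function of the $1$-neighbourhood of $E_k$ invades. Its mass is at most $C\Lambda^d$. This is the upper bound in Theorem \ref{thm:mass}.

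\subsection{A coarsening process and the lower bound}\label{sec:coarse}

We now dominate an arbitrary solution by a discrete process on intervals. It is a one-sided version of the rule ``the shortest domain disappears first'' of coarsening models \cite{BDG}. Controlling it by a quantity which is subadditive under mergers is an idea familiar from bootstrap percolation \cite{AL}. Here the relevant inequality is
\begin{equation}\label{eq:conc}
(a+b+\kappa a)^d\le a^d+b^d\quad\hbox{for }0<a\le b,\qquad\hbox{with equality only if }a=b .
\end{equation}
It holds because the two sides agree at $b=a$, and the right one grows faster in $b$.

Fix $k_0$ large. Let $v$ be an $\eta$-subsolution on $\R$ with $|v_x(0,\cdot)|\le C$ and $m:=\int v(0,\cdot)<\infty$. Let $\I_{k_0}$ be the family of the intervals $[jk_0^2,(j+1)k_0^2]$, $j\in\mathbb Z$, which meet $\{v(0,\cdot)>\delta\}$. Each of them carries a mass at least $c$, so $\#\I_{k_0}\le Cm$. For $k>k_0$, \emph{step $k$} turns $\I_{k-1}$ into $\I_k$ as follows:
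\begin{enumerate}
\item as long as two consecutive intervals are at distance less than $\kappa(k+1)^2$, replace them by their convex hull;
\item then delete the intervals of length at most $k^2$;
\item then extend the remaining ones by $K$ at both ends.
\end{enumerate}
The intervals of $\I_k$ have length at least $k^2$. Let $\Theta_k:=\sum_{k_0<j\le k}e^{\lambda_1(j^2+j)}$. Let $Z_k$ be the union, over all steps up to $k$, of the $K$-neighbourhoods of the intervals present after operation 1.

\begin{lem}\label{lem:process}
If $k>k_0$ and $\Theta_k\le1/\eta$, then
\begin{itemize}
\item[(a)] $v(\Theta_k,\cdot)\le\delta/2$ outside $\bigcup\I_k$, and $v\le2\delta$ on $[0,\Theta_k]\times(\R\setminus Z_k)$;
\item[(b)] $\sum_{I\in\I_k}|I|^d\le Cm$, \ $\#\I_k\le Cmk^{-2d}$, \ and \ $|Z_k|\le Cmk^{2-2d}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Assume that $v(\Theta_{k-1},\cdot)\le\delta$ outside $\bigcup\I_{k-1}$. We use the dual of Lemma \ref{lem:merge} with $T=e^{\lambda_1(k^2+k)}$. After operation 1, all the components of the complement have length at least $\kappa(k+1)^2\ge\lambda_0^{-1}\ln T+K$, so (i) applies to them. As $k^2\le\lambda_1^{-1}\ln T-K\ln\ln T$, (ii) applies across each deleted interval. This proves (a) by induction.

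(b) Write $\tilde a:=a+a^{3/4}$. Suppose that intervals of lengths $a\le b$ merge at step $k$ into one of length $\ell$. As $a\ge(k-1)^2$, we have $\ell-b\le(1+\kappa)a+5\kappa\sqrt a$. By concavity, for $k_0$ large,
$$\tilde\ell-\tilde b\le\big(1+\tfrac34a^{-1/4}\big)\big((1+\kappa)a+5\kappa\sqrt a\big)\le(1+\kappa)\tilde a .$$
By \eqref{eq:conc}, $\tilde\ell^{\,d}\le\tilde a^d+\tilde b^d$. So operations 1 and 2 do not increase $\sum\widetilde{|I|}{}^{\,d}$, and operation 3 multiplies it by at most $1+2K/k^2$. The product of these factors converges, which gives the first two bounds. With $n_j:=\#\I_j$, step $j$ adds to $Z_{j-1}$ a length at most $Cj^2(n_{j-1}-n_j)+2Kn_{j-1}$. Summing by parts, $|Z_k|\le Cm+C\sum_{j\le k}jn_j\le Cmk^{2-2d}$.
\end{proof}

The same proof shows that, after any step $k$, one may also \emph{erase} intervals on which $v(\Theta_k,\cdot)\le\delta$. The lemma remains true, with $\delta$ in place of $\delta/2$.

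\begin{proof}[End of the proof of Theorem \ref{thm:mass}]
For small $\eta$, take the largest $k$ with $\Theta_k\le1/\eta$, so that $k^2\sim\lambda_1^{-1}\ln(1/\eta)$. By (b), $\I_k$ is empty if $m\le c|\ln\eta|^d$. Hence
\begin{equation}\label{eq:ext}
\int v(0,\cdot)\le c|\ln\eta|^d\quad\Longrightarrow\quad v(t,\cdot)\le\delta/2\hbox{ for some }t\le1/\eta .
\end{equation}
If $u$ solves \eqref{eq:main}, then $|u_x(1,\cdot)|\le C$ and $\int u(1,\cdot)\le C\int u_0$. Applying \eqref{eq:ext} to $v=u(1+\cdot,\cdot)$ with $\eta=C\e$, we get $m_1(\e)\ge c\Lambda^d$.
\end{proof}

\subsection{The case of an isolated cluster}

The process above loses a constant factor in its first steps. To recover the sharp constant $\rho$, we show that an isolated cluster $I$ of mass less than $\rho|I|^d$ dies before it can merge. Otherwise we could cut it out, and obtain too cheap a competitor for problem \eqref{eq:pb} with a larger parameter.

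\begin{lem}\label{lem:local}
Fix $\gamma>0$ small, $0<\tau<\gamma$ and $0<\sigma\le\gamma^{2/d}\tau$. The following holds for $\e$ small enough. Let $u$ solve \eqref{eq:main} on $\R$, let $I=[a,b]$ have length $\ell\Lambda$ with $\tau/2\le\ell\le\gamma$, and let $D:=(1-\gamma)\kappa|I|$. Assume that:
\begin{itemize}
\item[(a)] $u(t_0,\cdot)\le\delta$ on the flanks $[a-D,a]$ and $[b,b+D]$, for some $t_0\in[1,\e^{-\sigma}/2]$;
\item[(b)] there are points $a'<a$ and $b'>b$, whose distances to $I$ lie in $[(1-\gamma)D/2,D/2]$, at which $u\le2\delta$ for $0<t\le\e^{-\sigma}$;
\item[(c)] $\int_{a'}^{b'}u_0\le\rho\,(1-6\gamma)^d|I|^d$.
\end{itemize}
Then $u\le\delta$ on $[a',b']$ for $3\e^{-(1-2\gamma)\ell}\le t\le\e^{-3\ell/2}$.
\end{lem}

\begin{proof}
Let $e_j:=\e^{(1-j\gamma)\ell}$. Then $e_1=e^{-\lambda_0D}$, and the ratios $e_{j+1}/e_j$ are exponentially large in $\Lambda$. Let $T:=1/e_2$ and $t_1:=t_0+\Lambda^2\le\e^{-\sigma}\le T/2$.

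{\bf Step 1: the competitor.} Take the least $k$ with $T_k\ge\e^{-\sigma}$. Consider two translates of the $1$-neighbourhood of $E_k$, which bring $p_k$ to $a'$ and to $b'$. Let $\tilde u_0$ equal $1$ on these sets and $u_0\mathbf 1_{[a',b']}$ elsewhere. Let $\tilde u$ solve \eqref{eq:main} with datum $\tilde u_0$ and with $e_5$ in place of $\e$. The added mass is at most $C(\sigma\Lambda)^d\le C\gamma^2|I|^d$, while
$$m_1(e_5)\ge(\rho-o(1))(1-5\gamma)^d|I|^d .$$
As $\gamma$ is small, (c) gives $\int\tilde u_0<m_1(e_5)$, so $\tilde u$ goes extinct. By Lemma \ref{lem:seed} and (b), $\tilde u\ge u$ at $a'$ and $b'$ up to time $t_1$. Since $e_5\ge\e$, comparison gives
\begin{equation}\label{eq:cut}
\tilde u(t_1,\cdot)\ge u(t_1,\cdot)\quad\hbox{on }[a',b'].
\end{equation}

{\bf Step 2: removing the influence of the outside.} For $x$ in a flank, let $z$ be the distance from $x$ to the ends of that flank. By the dual of Lemma \ref{lem:merge}(i), $u\le2\delta$ for $z\ge K$ and $t_0\le t\le2T$. In this region $u_t-u_{xx}\le-\nu u$. Comparing with exponentials, we get $u\le\Lambda^{-2}$ when $z\ge\sqrt\Lambda$ and $t\ge t_0+\sqrt\Lambda$. On $[-\Lambda^{-2},\Lambda^{-2}]$, both $f'$ and $f_\e'$ are at most $-\lambda^2$, where $\lambda:=\lambda_0-1/\Lambda$. A second comparison therefore gives
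\begin{equation}\label{eq:tail}
u(t,x)\le e^{-\lambda_0z+C\sqrt\Lambda}\quad\hbox{for }t_1\le t\le2T .
\end{equation}
On $[t_1,2T]\times[a',b']$, define
$$w:=u-\zeta,\qquad\zeta(x):=e_2\big(e^{\lambda(a-x)}+e^{\lambda(x-b)}\big).$$
Note that $\zeta\le2e_2e_1^{-1/2}$ is exponentially small. At $a'$ and $b'$ we have $e^{-2\lambda_0z}\le\e^{(1-\gamma)^2\ell}=\e^{\gamma^2\ell}e_2$, so \eqref{eq:tail} gives $w\le0$ there. Next, $w_t-w_{xx}=f_\e(u)+\lambda^2\zeta$. At distance at least $\sqrt\Lambda$ from $I$, we have $f(u)+\lambda^2\zeta\le f(w)$. Elsewhere $\zeta\le2e_2e^{\lambda_0\sqrt\Lambda}$. Hence
\begin{equation}\label{eq:w}
w_t-w_{xx}\le f(w)+e_3,\qquad|w_x|\le C .
\end{equation}

{\bf Step 3: using the extinction of $\tilde u$.} For $|\alpha|\le e_3$, let $W(t,x):=w(t,x+\alpha(t-t_1))-Ae_3$. By \eqref{eq:w}, $W_t-W_{xx}\le f(W+Ae_3)+Ce_3$. For $A=C/\nu$, the right-hand side is at most $f(W)+e_5g(W)$ wherever $W\ge0$. Indeed, $f'\le-\nu$ near $0$ and $1$, while $e_5g\gg e_3$ on $[\delta,1-\delta]$. Moreover $W<0$ at the ends of its domain. By \eqref{eq:cut}, $W\le\tilde u$. Letting $\alpha$ vary, we obtain
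$$\tilde u(T,\cdot)\ge\max w(T,\cdot)-Ae_3\quad\hbox{on an interval of length }e_3T\ge\Lambda^2 .$$
Assume that $\max w(T,\cdot)\ge\theta-e_4$. Since $f'(\theta)>0$ and $e_5\gg e_4$, the solution of $y'=f(y)+e_5g(y)$ starting from $\theta-2e_4$ reaches $1-\delta/2$ in a time $O(\Lambda)$. By \eqref{eq:speed}, $\tilde u$ then exceeds $1-\delta$ on an interval of length $\Lambda^2/2$. By \eqref{eq:inv} it invades, which contradicts Step 1.

Thus $w(T,\cdot)\le\theta-e_4$. The solution of $y'=f(y)+e_3$ starting from $\theta-e_4$ stays positive, and is below $\delta/2$ after a time $O(\Lambda)$. By \eqref{eq:w}, $u(2T,\cdot)\le\delta$ on $[a',b']$. By the dual of Lemma \ref{lem:merge}(i) in the flanks, this bound holds on $[a-D+K,b+D-K]$. One more application of that lemma, on this interval and for a duration $\e^{-3\ell/2}$, ends the proof.
\end{proof}

\subsection{The general case}

The \emph{gaps} of a compact set $Y\subset\R$ are the components of $\R\setminus Y$. We say that $Y$ is \emph{thick} if
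$$\min(|G|,|G'|)\le\kappa\dist(G,G')$$
for all distinct gaps $G,G'$ which are not both unbounded. This means that $Y$ has thickness at least $1/\kappa$ in the sense of Newhouse \cite{Newhouse}. The property passes to Hausdorff limits. It also passes to the part of $Y$ lying between two gaps which are at least as long as all the gaps between them. The next lemma is a form of Newhouse's dimension bound.

\begin{lem}\label{lem:thick}
Let $Y$ be thick. If $Y$ is a finite union of disjoint intervals $I$, then $\sum|I|^d\ge(\diam Y)^d$. In general $\Hd(Y)\ge(\diam Y)^d$. If equality holds and $\diam Y=1$, then $Y$ is a translate of $\mathcal K$.
\end{lem}

\begin{proof}
A longest bounded gap $G$ splits $Y$ into two thick sets, of diameters $a\le b$, and $|G|\le\kappa a$. So the first claim follows from \eqref{eq:conc} by induction. Any open cover of $Y$ by intervals can be replaced, without increasing $\sum|I|^d$, by a finite cover by disjoint closed intervals with endpoints in $Y$. Their union is thick, since its gaps are gaps of $Y$. This gives the second claim. In the case of equality, $(a+b+|G|)^d=\Hd(Y)\ge a^d+b^d$. Hence $a=b$, $|G|=\kappa a$, and equality holds for both halves. We conclude by iteration.
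\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
We often drop the index $n$, and $o(1)$ refers to $n\to\infty$. Constants may depend on $\sup_n\Lambda_n^{-d}\int u_0^n$. We run the process of Section \ref{sec:coarse} for $v=u(1+\cdot,\cdot)$ and $\eta=C\e$, up to the last step $k_*$ with $\Theta_{k_*}\le1/\eta$. Then $k_*^2\sim\Lambda$. As $u$ does not go extinct, $v(\Theta_{k_*},x_n)>\delta$ for some $x_n$. We translate so that $x_n=0$, and extract a subsequence such that $\mu_n\to\mu$ vaguely.

From now on lengths are measured in units of $\Lambda$. We give step $k$ the \emph{date} $s=k^2/\Lambda$; it corresponds to the time $\e^{-s+o(1)}$. Let $\I(s)$ and $Z(s)$ be the family and the set obtained after the last step of date at most $s$. We add to $Z(s)$ the set $\{\sup_{0<t\le1}u(t,\cdot)>\delta\}$. Its measure is $O(\Lambda^{d-1})$ by the Hardy--Littlewood maximal inequality, because $u(t,\cdot)\le Ce^{t\Delta}u_0$ for $t\le1$. For fixed $s\in(0,1)$ and large $n$, Lemma \ref{lem:process} gives
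\begin{equation}\label{eq:macro}
\sum_{I\in\I(s)}|I|^d\le C,\qquad\#\I(s)\le Cs^{-d},\qquad|Z(s)|\le Cs^{1-d}.
\end{equation}
The intervals of $\I(s)$ have lengths at least $s-o(1)$ and mutual distances at least $\kappa s-o(1)$. All the extensions made in operation 3 move an endpoint by at most $Kk_*/\Lambda=o(1)$.

{\bf Step 1: choice of a scale.} Fix $\gamma$ small, and let $\beta:=\min(\gamma^{2/d},\gamma^{3/(1-d)})$. An \emph{irregular event} of date $s$ is either a deletion, or a merger involving an interval longer than $(1+\gamma)s$. We locate it at the midpoint of the deleted interval or of the filled gap. The function $a^d+b^d-(a+b+\kappa s)^d$ is increasing in $a$ and in $b$, and vanishes at $a=b=s$. Hence an irregular event lowers $\sum|I|^d$ by at least $c_\gamma s^d$, while any other merger raises it by at most $o(1)$. After a fixed positive date, the number of events is bounded.

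Choose $M$ values of $\tau$ for which the windows $[\beta\tau/2,\tau/\gamma]$ are disjoint subsets of $(0,\gamma)$. By \eqref{eq:macro}, one of these windows contains at most $C/(Mc_\gamma(\beta\tau)^d)$ irregular events. Taking $M=M(\gamma)$ large and extracting a subsequence, we find $\tau$, independent of $n$, whose window contains at most $\gamma^3\tau^{-d}$ irregular events. Let $\sigma:=\beta\tau$.

{\bf Step 2: most clusters are isolated.} For $I\in\I(\tau)$, let $D_I:=(1-\gamma)\kappa|I|$. We say that $I$ is \emph{good} if:
\begin{itemize}
\item[(G1)] $|I|\le\tau/\gamma$;
\item[(G2)] no irregular event of the window is located within distance $(1+\kappa)\tau/\gamma$ of $I$;
\item[(G3)] there are points $a_I',b_I'\notin Z(2\sigma)$, to the left and to the right of $I$, whose distances to $I$ lie in $[(1-\gamma)D_I/2,D_I/2)$.
\end{itemize}
Assume (G1) and (G2). Then no other interval of $\I(\tau)$ lies within distance $D_I$ of $I$. Otherwise, by the date $(1-\gamma)|I|+o(1)$, either the gap next to $I$ would be filled, or the interval on its other side would be deleted. Both events are irregular and are excluded by (G2). Moreover, nothing is deleted near $I$ between the dates $\sigma/2$ and $\tau$. So every interval of $\I(\sigma/2)$ within distance $D_I$ of $I$ is contained in $I$. By Lemma \ref{lem:process}(a), good intervals therefore satisfy hypotheses (a) and (b) of Lemma \ref{lem:local}. The associated intervals $[a'_I,b'_I]$ are disjoint.

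We claim that
\begin{equation}\label{eq:bad}
\sum_{I\in\I(\tau)\text{ not good}}|I|^d\le C\gamma^{1-d}.
\end{equation}
The intervals violating (G1) contribute at most $(\tau/\gamma)^{d-1}|Z(\tau)|\le C\gamma^{1-d}$. Each of the others contributes at most $(\tau/\gamma)^d$, so it suffices to show that there are at most $C\gamma^2\tau^{-d}$ of them. An event is close to at most $C/\gamma$ intervals, which settles (G2). If $I$ violates only (G3), then $Z(2\sigma)$ contains an interval of length $c\gamma\tau$ within distance $D_I/2$ of $I$. These intervals are disjoint, so their number is at most $C\sigma^{1-d}/(\gamma\tau)\le C\gamma^2\tau^{-d}$. This proves \eqref{eq:bad}.

{\bf Step 3: erasing the light clusters.} A good interval is \emph{light} if $\mu_n([a_I',b_I'])\le\rho(1-6\gamma)^d|I|^d$. We run the process again from $\I(\tau)$, and now erase each light $I$ at the date $\max\{\tau,(1-3\gamma/2)|I|\}$. At that date $I$ has not merged, since its neighbours are at distance at least $D_I-o(1)$. By Lemma \ref{lem:local}, $v\le\delta$ on it, so the erasure is allowed.

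In the new process, \eqref{eq:macro} still holds and the origin still belongs to an interval of the last family. The length of this interval lies between $1-o(1)$ and $C$. Let $X_n^\gamma$ be the union of the intervals of $\I(\tau)$ from which it was built. None of them is light. Up to extraction, $X_n^\gamma$ converges to a finite union of intervals $X^\gamma\subset[-C,C]$, with $\diam X^\gamma\ge1$.

The set $X^\gamma$ is thick. Indeed, consider two gaps $G,G'$ of $X^\gamma_n$, not both unbounded. Say that $G$ is filled first, at the date $s$. Then $|G|\le\kappa s+o(1)$. One of the two intervals being merged lies between $G$ and $G'$, up to $o(1)$, and its length is at least $s-o(1)$.

Finally, let $B$ be a compact interval and let $B^+$ be its closed $C\gamma$-neighbourhood. Since no component of $X_n^\gamma$ is light, \eqref{eq:macro} and \eqref{eq:bad} give
\begin{equation}\label{eq:lower}
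\mu(B^+)\ge\rho\sum_{I\subset B}|I|^d-C\gamma^{1-d},
\end{equation}
where $I$ ranges over the components of $X^\gamma$.

{\bf Step 4: conclusion.} Let $X$ be a Hausdorff limit of $X^\gamma$ along a sequence $\gamma\to0$. It is thick and $\diam X\ge1$, so it has no isolated point, and $\Hd(X)\ge1$. By \eqref{eq:macro}, for $\gamma<s<1$ the set $X^\gamma$ is covered by $Cs^{-d}$ intervals of total length $Cs^{1-d}$. The same is true of $X$. Hence $X$ is Lebesgue negligible, and it is a Cantor set.

For $r>0$, remove from the convex hull of $X$ the gaps of length at least $r$, and let $B$ be one of the remaining intervals. The two gaps adjacent to $B$ are strictly longer than the longest gap inside $B$. So $B$ is a limit of intervals $B^\gamma$ with the same property relative to $X^\gamma$, and $X^\gamma\cap B^\gamma$ is thick. Lemma \ref{lem:thick} and \eqref{eq:lower} yield $\mu(B)\ge\rho|B|^d$. As $r\to0$, these intervals form disjoint covers of $X$ whose mesh tends to $0$. Therefore $\rho\Hd(X\cap Y)\le\mu(Y)$ for every compact set $Y$. This proves the first part.

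Under the hypothesis of the second part,
$$\rho\le\rho(\diam X)^d\le\rho\Hd(X)\le\mu(\R)\le\rho .$$
By Lemma \ref{lem:thick}, $X$ is a translate of $\mathcal K$, and $\mu=\rho\Hd|_X$. No mass is lost, so the convergence is narrow. The argument applies to any subsequence, so the whole sequence converges after translation.
\end{proof}

\section{Proof of the applications}

\subsection{Two intervals}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $L=\ell\Lambda$ and $r=y\Lambda$, with $\ell>0$ fixed and $\e$ small. If $\ell>1$, the solution invades by \eqref{eq:inv}. If $\kappa\ell>2y$ and $2\ell+2y>1$, we apply Lemma \ref{lem:merge}(ii) with $T=\e^{-s}$, where $2y/\kappa<s<\ell$. The two intervals merge, and \eqref{eq:inv} applies again.

For extinction we use the dual of Lemma \ref{lem:merge}(ii), with $T=\e^{-s}$. If $2\ell+2y<1$, we take $s\in(2\ell+2y,1)$ and apply it to the two outer half-lines. If $\ell<\min(1,2y/\kappa)$, we take $s$ between these two numbers and apply it to $(-r,r)$ and each half-line. In both cases $u(T,\cdot)\le\delta$ on $\R$. These four cases cover every $\ell$ other than the announced limit.
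\end{proof}

\subsection{Higher dimensions}

Let $N\ge2$, and write $x=(x',x_N)$. Let $A(t)$ be closed sets such that $\xi=\dist(x,A(t))$ is continuous. Let $x_0\notin A(t_0)$, with nearest point $y_0\in A(t_0)$. Assume that, near $(t_0,y_0)$, the sets $A(t)$ contain a smoothly moving hypersurface through $y_0$, whose normal velocity towards $x_0$ is at most that of mean curvature flow. In coordinates where $y_0=0$ and $x_0$ lies on the positive $x_N$-axis, it is a graph $x_N=\Gamma(t,x')$ with $\nabla\Gamma=0$ and $\Gamma_t\le\Delta\Gamma$ at $(t_0,0)$. Then $\hat\xi=x_N-\Gamma$ touches $\xi$ from above. If this holds for all $(t_0,x_0)$, then $\xi$ is $0$-admissible, and we call $A$ a \emph{subflow}. Finite unions of subflows are subflows. Examples are hyperplanes, spheres of radius $R(t)=\sqrt{R^2-2(N-1)t}$, and the exteriors of these spheres.

\begin{lem}\label{lem:shell}
There exist $c_2,C_2>0$ such that, for small $\e$:
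\begin{itemize}
\item[(i)] if $R=C_2/\e$ and $u\ge1-\delta$ on $\{\,||x|-R|\le\Lambda\}$ at some time, then $u$ invades;
\item[(ii)] if $R=c_2/\e$ and $u\le\delta$ on $\{|x|\ge2R\}$ at some time, then $u$ goes extinct.
\end{itemize}
\end{lem}

\begin{proof}
(i) Apply Lemma \ref{lem:barrier} to the shrinking sphere, with $\eta=\eta_\e$, $w_0=\Lambda$ and $T=R^2/(4N)$. For large $C_2$ we have $w(T)\ge c_1\e T/2\ge2R$, so $u(T,\cdot)\ge1-\delta$ on $B_{2R}$. Then apply it for all later times with $w_0=R$ and $\xi=(|x|-R)_+$, which is $\eta_\e$-admissible for large $C_2$.

(ii) Apply the dual of Lemma \ref{lem:barrier}, with $\eta=C\e$ and $w_0=R$, to the exterior of the sphere of initial radius $3R$, until the time $T$ at which it vanishes. For small $c_2$ we have $w(t)\ge R-K_1-C\e R^2\ge R/2$. Hence $u(T,\cdot)\le\delta$ everywhere.
\end{proof}

The next lemma is where radial symmetry is broken. The idea is to thicken a sheet by placing a few hollow cells on it. The cells fill up, by the fattening phenomenon of mean curvature flow \cite{ES}, and their content then spreads along the sheet.

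\begin{lem}\label{lem:sheet}
For all large $R$, there is a Borel set $S$ with $|S|\le CR^{N-1}$ such that the solution with $\e=0$ and datum $\mathbf 1_S$ is, at some time, at least $1-\delta$ on $\{\,||x|-R|\le R^{1/48}/2\}$.
\end{lem}

\begin{proof}
Write $u_E$ for the solution with $\e=0$ and datum $\mathbf 1_E$. We say that $\mathcal P(h,\omega)$ holds if there are a Borel set $E$ and a time $t_*\in(0,h^4]$ such that
$$u_E(t_*,\cdot)\ge1-\delta/2\hbox{ on }\{|x_N|\le h\},\qquad\limsup_{D\to\infty}\frac{|E\cap([-D,D]^{N-1}\times\R)|}{(2D)^{N-1}}\le\omega .$$
A slab and a small time give $\mathcal P(h_0,2h_0+2)$. Assume $\mathcal P(h,\omega)$, with $h$ large.

{\bf Step 1: bending the sheet.} Let $L=h^4$ and $D=(C_0+3)L$. After a horizontal translation, $E':=E\cap([-D,D]^{N-1}\times\R)$ has measure at most $2\omega(2D)^{N-1}$. By \eqref{eq:speed}, $u_{E'}(t_*,\cdot)\ge1-\delta$ on $\{|x'|\le2L,\ |x_N|\le h\}$. For $R\ge h^8$, let
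$$\Sigma_R:=\partial B_R\cup\big(B_R\cap\{x_1\cdots x_N=0\}\big).$$
Cover the sphere and each of the $N$ discs by $C(R/L)^{N-1}$ balls of radius $L$ centred on it. In each ball, the surface is within $L^2/R\le1$ of its tangent plane at the centre. Placing a rotated copy of $E'$ at each centre, we obtain a set $S_R$ such that
\begin{equation}\label{eq:SR}
|S_R|\le C\omega R^{N-1},\qquad u_{S_R}(t_*,\cdot)\ge1-\delta\hbox{ on }\{\dist(\cdot,\Sigma_R)\le h/2\}.
\end{equation}

{\bf Step 2: filling the cells.} For $e\in\{\pm1\}^N$, let $O_e(t)$ be the intersection of $B_{R(t)}$, of the open orthant containing $e$, and of the open ball with centre $Re/N$ and squared radius $R^2(1-1/N)-2(N-1)t$. Let
$$A(t):=\overline{B_{R(t)}}\setminus\bigcup_eO_e(t),\qquad0\le t\le R^2/(2N).$$
In the orthant one has $x\cdot e>|x|$, so that $|x-Re/N|^2<R^2(1-1/N)$ if $|x|<R$. Hence $A(0)=\Sigma_R$. At the final time, $A(t)=\overline{B_{2a}}$ with $a:=R/(2\sqrt N)$. The distance to $A(t)$ is $(|x|-R(t))_++\sum_e\dist(x,\R^N\setminus O_e(t))$, which is continuous. Each boundary point of $A(t)$ lies on the large sphere, or else on a coordinate hyperplane, or else on a small sphere, and this surface is locally contained in $A(t)$. So $A$ is a subflow.

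{\bf Step 3: spreading a ball along the sheet.} Let $p:=(N+1)^2$, $y:=1-|x'|^2/(a^2+t)$, and
$$\Gamma(t,x'):=\frac a4\Big(1+\frac t{a^2}\Big)^{-p}y_+^2 .$$
We have $|\nabla\Gamma|\le1$, so the eigenvalues of $\mathsf M={\rm Id}-\nabla\Gamma\otimes\nabla\Gamma/(1+|\nabla\Gamma|^2)$ lie in $[1/2,1]$. Where $y>0$, the inequality $\Gamma_t\le{\rm tr}(\mathsf MD^2\Gamma)$ thus follows from
$$-py^2+2y(1-y)\le4(1-y)-4(N-1)y,$$
which holds by the choice of $p$. Hence $\{0\le x_N\le\Gamma(t,x')\}$ is a subflow. It starts inside $\overline{B_{2a}}\cup\{x_N=0\}$. For $Q>1$, at time $(Q^2-1)a^2$ it contains $\{|x'|\le Qa/2,\ 0\le x_N\le aQ^{-2p}/8\}$.

{\bf Step 4: iteration.} Take $R=h^8$ and $Q=R^{1/(10p)}$. Starting at time $t_*$, apply Lemma \ref{lem:barrier} twice to $u_{E\cup S_R}$, with $\eta=R^{-3}$: first to $A(t)\cup\{x_N=0\}$, then to the subflow of Step 3. This is allowed since $h\gg\ln R$. At some time less than $R^3=(h^6)^4$, we get $u_{E\cup S_R}\ge1-\delta/2$ on $\{|x'|\le Qa/2,\ 0\le x_N\le2h^6\}$. Adding to $E$ all the translates of $S_R$ by the horizontal lattice $(Qa/\sqrt N)\mathbb Z^{N-1}$, and shifting vertically, we conclude that
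$$\mathcal P(h,\omega)\ \Longrightarrow\ \mathcal P\big(h^6,\ \omega(1+CQ^{1-N})\big).$$
Along the sequence $h_{j+1}=h_j^6$, the product of these factors converges. So $\mathcal P(h_j,C)$ holds for all $j$. Given a large $R$, we apply \eqref{eq:SR} with $h_j^8\le R<h_j^{48}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
{\bf Step 1: radial data.} Let $u=u(t,r)$ be a radial solution and let $r_0\asymp1/\e$. Let $v$ solve
$$v_t=v_{rr}+\frac{N-1}{\max(r,r_0)}v_r+f_\e(v)\quad\hbox{on }\R,\qquad v(0,r)=u_0(r)\mathbf 1_{r>r_0}.$$
By the maximum principle, $|u-v|\le e^{Ct-(r-r_0)}$ for $r\ge r_0$. Hence $|u-v|\le\delta/2$ for $r\ge3r_0/2$ and $t\le1+\e^{-1/2}$. Moreover $\int v(1,\cdot)\le C\int v(0,\cdot)$, and $|v_r|\le C$ for $t\ge1$. So $v(1+\cdot,\cdot)$ is both a $\sqrt\e$-subsolution and a $\sqrt\e$-supersolution on $\R$.

For the lower bound, take $r_0=c_2/\e$. If $\int_{\R^N}u_0\le c\e^{1-N}\Lambda^d$ with $c$ small, then \eqref{eq:ext} applies to $v(1+\cdot,\cdot)$ with $\eta=\sqrt\e$. At some time we then have $u\le\delta$ for $r\ge2r_0$, and $u$ goes extinct by Lemma \ref{lem:shell}(ii).

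For the upper bound, take $R=2r_0=C_2/\e$, and the largest $k$ with $L_k\le\Lambda/2$. Then $T_k\le\e^{-1/2}$, and a bounded number of translates of $[0,L_k]$ cover $[R-\Lambda,R+\Lambda]$. Let $E$ be the union of the corresponding translates of $E_k$. Let $u_0(r)$ be the indicator function of the $C$-neighbourhood of $E$, with $C$ large enough to have $v(1,\cdot)\ge1-\delta$ on $E$. By Lemma \ref{lem:seed} and Lemma \ref{lem:shell}(i), $u$ invades. Its initial mass is at most $C\e^{1-N}\Lambda^d$.

{\bf Step 2: general data.} The upper bound follows from Lemma \ref{lem:sheet} with $R=C_2/\e$, the comparison principle, and Lemma \ref{lem:shell}(i).

For the lower bound, let $G(s):=\int_0^sg$, $\Phi(s):=\int_0^s\sqrt{2F}$ and $\mathcal E(v):=\int\frac12|\nabla v|^2+F(v)$. On $[0,1]$ we have $G(s)+s^2\le C(F(s)+\Phi(s)^{N/(N-1)})$. For $v\in H^1(\R^N;[0,1])$, the Sobolev inequality in $W^{1,1}$ applied to $\Phi(v)$ gives
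\begin{equation}\label{eq:sob}
\int G(v)+\int v^2\le C\int F(v)+C\Big(\int F(v)\int|\nabla v|^2\Big)^{\frac N{2(N-1)}}.
\end{equation}
Hence, for some $c_3>0$, the bound $\mathcal E(v)\le c_3\e^{1-N}$ implies $\e\int G(v)\le\frac14\mathcal E(v)$, and even $\e\int G(v)\le\frac14\int F(v)$ if $N=2$. Steady states in $H^1$ satisfy the Pohozaev identity \cite{BL}
$$\frac{N-2}{2N}\int|\nabla v|^2+\int F(v)=\e\int G(v).$$
So $0$ is the only one with $\mathcal E(v)\le c_3\e^{1-N}$.

If $\int u_0\le c\e^{1-N}$ with $c$ small, then $\mathcal E(u(1,\cdot))\le C\int u_0^2\le\frac12c_3\e^{1-N}$. The quantity $\mathcal E(u)-\e\int G(u)$ decreases at the rate $\int u_t^2$. By continuity, $\mathcal E(u(t,\cdot))\le\frac23c_3\e^{1-N}$ for all $t\ge1$. It follows that $\int_1^\infty\!\int u_t^2<\infty$, and $u(t,\cdot)$ is bounded in $H^1$ by \eqref{eq:sob}. If $u$ did not go extinct, translates of $u(t_n,\cdot)$ would converge locally, for some $t_n\to\infty$, to a steady state $v\in H^1$ with $v(0)\ge\delta$ and $\mathcal E(v)\le c_3\e^{1-N}$. This is a contradiction.
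\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} M. Aizenman and J. L. Lebowitz. Metastability effects in bootstrap percolation. \emph{J. Phys. A} 21, 1988.
\bibitem{ADHR} M. Alfaro, Y. Du, F. Hamel and L. Roques. Thresholds, fragmentation and symmetrization in parabolic equations. arXiv:2607.04807.
\bibitem{ADF} M. Alfaro, A. Ducrot and G. Faye. Quantitative estimates of the threshold phenomena for propagation in reaction-diffusion equations. \emph{SIAM J. Appl. Dyn. Syst.} 19, 2020.
\bibitem{AHR} M. Alfaro, F. Hamel and L. Roques. Propagation or extinction in bistable equations: the non-monotone role of initial fragmentation. arXiv:2304.00828.
\bibitem{BL} H. Berestycki and P.-L. Lions. Nonlinear scalar field equations, I. \emph{Arch. Rational Mech. Anal.} 82, 1983.
\bibitem{BDG} A. J. Bray, B. Derrida and C. Godr\`eche. Non-trivial algebraic decay in a soluble model of coarsening. \emph{Europhys. Lett.} 27, 1994.
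\bibitem{CarrPego} J. Carr and R. L. Pego. Metastable patterns in solutions of $u_t=\e^2u_{xx}-f(u)$. \emph{Comm. Pure Appl. Math.} 42, 1989.
\bibitem{Chen} X. Chen. Generation, propagation, and annihilation of metastable patterns. \emph{J. Differential Equations} 206, 2004.
\bibitem{DuMatano} Y. Du and H. Matano. Convergence and sharp thresholds for propagation in nonlinear diffusion problems. \emph{J. Eur. Math. Soc.} 12, 2010.
\bibitem{ESS} L. C. Evans, H. M. Soner and P. E. Souganidis. Phase transitions and generalized motion by mean curvature. \emph{Comm. Pure Appl. Math.} 45, 1992.
\bibitem{ES} L. C. Evans and J. Spruck. Motion of level sets by mean curvature, I. \emph{J. Differential Geom.} 33, 1991.
\bibitem{FM} P. C. Fife and J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Rational Mech. Anal.} 65, 1977.
\bibitem{FuscoHale} G. Fusco and J. K. Hale. Slow-motion manifolds, dormant instability, and singular perturbations. \emph{J. Dynam. Differential Equations} 1, 1989.
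\bibitem{GRH} J. Garnier, L. Roques and F. Hamel. Success rate of a biological invasion in terms of the spatial distribution of the founding population. \emph{Bull. Math. Biol.} 74, 2012.
\bibitem{MNT} I. Mazari, G. Nadin and A. I. Toledo Marrero. Optimisation of the total population size with respect to the initial condition for semilinear parabolic equations: two-scale expansions and symmetrisations. \emph{Nonlinearity} 34, 2021.
\bibitem{Nadin} G. Nadin. On the instability of threshold solutions of reaction-diffusion equations, and applications to optimization problems. arXiv:2311.07154.
\bibitem{NT} G. Nadin and A. I. Toledo Marrero. On the maximization problem for solutions of reaction-diffusion equations with respect to their initial data. \emph{Math. Model. Nat. Phenom.} 15, 2020.
\bibitem{Newhouse} S. E. Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES} 50, 1979.
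\bibitem{Polacik} P. Pol\'a\v cik. Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\R^N$. \emph{Arch. Rational Mech. Anal.} 199, 2011.
\bibitem{Zlatos} A. Zlato\v s. Sharp transition between extinction and propagation of reaction. \emph{J. Amer. Math. Soc.} 19, 2006.
\end{thebibliography}

\end{document}
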